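\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fX}{\mathfrak X}
\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ch}{ch}

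\title[Ritter--Weiss Modules and the Classical Main Conjecture]{The Equivariant Main Conjecture for Ritter--Weiss Modules from the Classical Main Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H/F$ be an abelian CM extension of a totally real field, $p$ an odd prime, and $H_\infty$ the cyclotomic $\Z_p$--extension of $H$. Gambheera and Popescu proved that the Ritter--Weiss module $\nabla_S^T(H_\infty)_p^-$ has a square presentation whose determinant is the equivariant $p$--adic $L$--function. Their proof rests on a strengthening of the theorem of Dasgupta and Kakde on the Brumer--Stark conjecture. We deduce their result directly from Wiles's character--by--character main conjecture, using class field theory and the Chebotarev density theorem. No assumption is made on $\mu$--invariants.
\end{abstract}

\maketitle

\section{Introduction}

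Fix an odd prime $p$, a totally real number field $F$, and a CM field $H$ which is finite and abelian over $F$. Let $H_\infty=\bigcup H_n$ be the cyclotomic $\Z_p$--extension of $H$ and put $\cG:=G(H_\infty/F)$. We write $S_\infty$, $S_p$ and $S_{ram}$ for the sets of places of $F$ which are infinite, $p$--adic and ramified in $H_\infty$, respectively. Let $S$ and $T$ be finite, disjoint sets of places of $F$ with
\begin{equation}\label{hyp}
S_\infty\cup S_p\subseteq S,\qquad S_{ram}\subseteq S\cup T,\qquad T\not\subseteq S_{ram}.
\end{equation}
A subscript $p$ means $\otimes\,\Z_p$, and a superscript $-$ means the part on which complex conjugation acts by $-1$.

The Stickelberger element $\Theta_S^T(H_n/F)$ is defined by its values at the characters $\chi$ of $G(H_n/F)$:
$$\chi(\Theta_S^T(H_n/F))=L_S(\chi^{-1},0)\prod_{v\in T}(1-\chi^{-1}(v)\N v),$$
where $\chi^{-1}(v)=0$ if $\chi$ is ramified at $v$. Under \eqref{hyp} it lies in $\Z_p[G(H_n/F)]^-$, by Deligne--Ribet \cite{DR}, Cassou-Nogu\`es \cite{CN} and a lemma of Kurihara (see \cite[Lemma 3.4, Remark 3.6]{DK}). The limit of these elements is $\Theta_S^T(H_\infty/F)\in\Z_p[[\cG]]^-$. Its algebraic counterpart is the projective limit $\nabla_S^T(H_\infty)_p$ of the Ritter--Weiss modules $\nabla_S^T(H_n)_p$, which are recalled in \S3. Our goal is a short proof of the following result, which is Theorem 1.1 of \cite{GP2}.

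\begin{theorem}[Gambheera--Popescu]\label{main}
Under hypotheses \eqref{hyp},
$$\Fitt_{\Z_p[[\cG]]^-}\bigl(\nabla_S^T(H_\infty)_p^-\bigr)=\bigl(\Theta_S^T(H_\infty/F)\bigr),$$
and for some $k\geq 1$ there is an exact sequence
$$0\longrightarrow(\Z_p[[\cG]]^-)^k\longrightarrow(\Z_p[[\cG]]^-)^k\longrightarrow\nabla_S^T(H_\infty)_p^-\longrightarrow 0.$$
Thus $\nabla_S^T(H_\infty)_p^-$ is quadratically presented, and has projective dimension $1$ unless it is zero.
\end{theorem}

When Iwasawa's $\mu$--invariant vanishes, equivariant main conjectures of this kind follow from the classical one, proved by Wiles \cite{Wiles}; see Ritter--Weiss \cite{RW2} and Greither--Popescu \cite{GrP}. The unconditional proofs known to us all depend instead on the theorem of Dasgupta and Kakde \cite[Theorem 3.3]{DK}, which is proved with group ring valued Hilbert modular forms; see \cite{JN}, \cite{BBDS}, \cite{GP1} and the survey in \cite[\S1.2]{DKS}. In particular, the proof in \cite{GP2} starts from an extension of that theorem to the sets \eqref{hyp}, obtained in \cite{GP1}. It then transposes from Selmer modules to Ritter--Weiss modules, studies the transition maps, and generalizes a theorem of Greither and Kurihara on limits of Fitting ideals.

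We use none of these results. Apart from the integrality above and the class number formula, our only input on $L$--values is Wiles's theorem. That theorem is deep, but it amounts to Theorem \ref{main} with $p$ inverted (see \S\ref{classical}), so every proof must use it or reprove it. It says nothing about congruences between different characters, which are the added content of Theorem \ref{main}. We prove these congruences directly, and the finite level statement from which \cite{GP2} starts becomes a corollary.

\medskip

{\bf The method and its sources.} Let $f$ be the determinant of a square presentation of our module, and $\Theta$ the $p$--adic $L$--function. Wiles's theorem shows that $f$ divides $\Theta$ after inverting $p$, and if $f$ has $\mu$--invariant zero, then no denominator can occur. In general, we twist by a character which is ramified at $d+1$ auxiliary primes and depends on an integer $a$. Both $f$ and $\Theta$ then vanish to order $d$ in the direction of the twist. Their leading terms are, up to a common factor, the values at $a$ of two polynomials
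$$\Phi(x)=fx^d+\cdots,\qquad Z(x)=\Theta x^d+\cdots.$$
The primes can be chosen so that \emph{$\Phi(a)$ has $\mu$--invariant zero, whether or not $f$ does.} Wiles's theorem for the twists then gives $\Phi(a)\mid Z(a)$ for all $a$, and a lemma on polynomials gives $f\mid\Theta$.

Several ingredients are borrowed. The leading terms are Kolyvagin derivatives of Stickelberger elements, as studied by Kurihara \cite{Kurihara}, and we extract them by the inclusion--exclusion argument of Darmon \cite{Darmon}. The choice of primes is modelled on the core vertices of Mazur and Rubin \cite{MR}. The use of an extra prime and of the quotient by a norm element comes from Wiles \cite{WilesB} and Greither \cite{Greither}, and the compactness argument is a simple form of patching \cite{TW}. The description of Ritter--Weiss modules by Galois cocycles is essentially that of \cite[\S4.2]{DK2}. Square presentations are lifted along a different tower by Kumar \cite{Kumar}. For related recent work on Euler systems in the presence of $\mu$--invariants, see Xu \cite{Xu} and \cite[\S5]{Rigidity}. The step which we believe to be new is the comparison of $\Phi$ with $Z$, and with it the removal of the hypothesis $\mu=0$ by means of Wiles's theorem alone.

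\medskip

Section 2 contains two lemmas on divisibility. In Section 3 we describe the Ritter--Weiss modules by generators and relations. In Section 4 we choose the auxiliary primes, compute the leading terms and prove Theorem \ref{main}.

\section{Algebraic Preliminaries}

Let $\Gamma\cong\Z_p$ have topological generator $\gamma$. Put $\Lambda:=\Z_p[[\Gamma]]$, $t:=\gamma-1$ and $\omega_n:=\gamma^{p^n}-1$. All rings are commutative, and the relations of a presentation are the columns of its matrix. If $M'$ is obtained from a finitely presented module $M$ by adjoining one generator $b$ and one relation $rb=y$, with $y\in M$, then expanding the maximal minors along the new row gives
\begin{equation}\label{adjoin}
\Fitt(M')=r\cdot\Fitt(M).
\end{equation}

\subsection{Divisibility and $\mu$--invariants}
Let $R$ be a $\Lambda$--algebra which is free of finite rank. For $f\in R$, let $\mu(f)\leq\infty$ be the exponent of $p$ in $\N_{R/\Lambda}(f)$. Since $f$ divides its norm, it is a non zero--divisor if $\mu(f)<\infty$, and it is a non zero--divisor on every $R/p^m$ if $\mu(f)=0$.

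\begin{lemma}\label{gauss} With notations as above, the following hold.
\begin{enumerate}
\item If $\mu(f)<\infty$ and $\theta\in R\cap fR[1/p]$, then $p^{\mu(f)}\theta\in fR$.
\item Let $f_n\to hg$ and $\theta_n\to hz$ be convergent sequences in $R$, with $\theta_n\in f_nR[1/p]$. If $\mu(h)<\infty$ and $\mu(g)=0$, then $z\in gR$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The coordinates of $\theta/f$ in a $\Lambda$--basis lie in $\Lambda[1/p]$ and in $\N_{R/\Lambda}(f)^{-1}\Lambda$. Since $\Lambda$ is factorial, they lie in $p^{-\mu(f)}\Lambda$.

(2) Put $c:=\mu(hg)$. Since $p^{c+1}\Lambda$ is closed, $\mu(f_n)\leq c$ for large $n$, and so $p^c\theta_n\in f_nR$ by (1). By compactness, $p^chz\in hgR$. Cancel $h$ and apply (1) to $g$.
\end{proof}

\subsection{Leading coefficients of polynomials}\label{polys}
Now let $R:=\cO[P][[\Gamma]]$, where $\cO$ is a finite unramified extension of $\Z_p$ with residue field $\F$, and $P$ is a finite abelian $p$--group. Let $\fq$ be the kernel of the natural map $R\to\Omega:=\F[[t]]$. It is nilpotent modulo $p$. Hence an element outside $\fq$ is a unit in $(R/p)[1/t]$, and has $\mu=0$.

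\begin{lemma}\label{poly}
Let $\Phi=fx^d+\cdots$ and $Z=\theta x^d+\cdots$ be polynomials in $R[x]$ of degree at most $d$. Let $\varpi=\gamma-u$, with $u\in1+p\Z_p$, be an element which does not divide $\N_{R/\Lambda}(f)$. Assume that
\begin{enumerate}
\item[(a)] modulo $\varpi$, the polynomial $\Phi$ is $f$ times a monic polynomial;
\item[(b)] modulo $\fq$, the polynomial $\Phi$ is a nonzero constant;
\item[(c)] $Z(a)\in\Phi(a)R$, for all $a\in\Z$.
\end{enumerate}
Then $\theta\in fR$.
\end{lemma}

\begin{proof}
It suffices to show that $fZ=\theta\Phi$, because $\Phi(0)$ is a non zero--divisor which divides $Z(0)$. We check this after applying a character $\chi$ of $P$, which maps $R$ to the factorial ring $\Lambda_\chi:=\cO[\chi][[\Gamma]]$. Let $\pi$ be a uniformizer of $\cO[\chi]$. Divide $\chi(\Phi)$ and $\chi(Z)$ by their greatest common divisor in $\Lambda_\chi[x]$, and call the results $\Phi_1$ and $Z_1$. By (b) and (c), for each $a\in\Z$ the element $\Phi_1(a)$ is prime to $\pi$ and divides $Z_1(a)$.

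The ideal $(\Phi_1,Z_1)$ contains a nonzero $r\in\Lambda_\chi$, and every $\Phi_1(a)$ divides $r$. Let $\ell$ be a prime factor of $r$ not associate to $\pi$. Then $\Lambda_\chi/\ell$ is a domain of characteristic zero. So, if $\ell$ divided $\Phi_1(a)$ for infinitely many $a$, it would divide both $\Phi_1$ and $Z_1$. It follows that $\Phi_1(a)$ is a unit for some $a$.

The leading coefficient $f_1$ of $\Phi_1$ divides $\chi(f)$, which is nonzero in $\Lambda_\chi/\varpi=\cO[\chi]$. By (a) and Gauss's lemma, $\Phi_1$ is $f_1$ times a monic polynomial modulo $\varpi$. Evaluating at $a$ shows that $f_1$ is a unit. Thus $\Phi_1$ keeps its degree modulo $\pi$, where by (b) it divides a nonzero constant. Therefore $\Phi_1$ is a unit of $\Lambda_\chi$, and $\chi(\Phi)$ divides $\chi(Z)$. Since $\chi(\Phi)$ has degree $d$, the quotient is constant. Hence $\chi(fZ-\theta\Phi)=0$.
\end{proof}

\section{The Ritter--Weiss Modules}

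For every place $v$ of $F$ we choose, arbitrarily, a place of $\overline F$ above it. This gives inertia and decomposition groups $I_v\subseteq G_{F_v}\subseteq G_F$, and a place $w$ above $v$ in each finite extension of $F$. We also fix $v_\infty\in S_\infty$.

\subsection{Definition and first properties}
We recall the construction of \cite{RW} and \cite[Appendix A]{DK}. Let $K/F$ be a finite abelian CM extension, with group $G$, for which $S$ and $T$ satisfy \eqref{hyp}. Its Weil group $\mathcal W$ is an extension of $G$ by the id\`ele class group $C_K$. Put $D:=\Z[G]\otimes_{\Z[\mathcal W]}\Delta\mathcal W$, where $\Delta$ denotes the augmentation ideal. Then $C_K\subseteq D$, and a $G$--linear map $D\to M$ is the same as a crossed homomorphism $\mathcal W\to M$. The Weil group $\mathcal W_v$ of $K_w/F_v$ gives a $G_w$--module $V_w\supseteq K_w^\times$ in the same way.

Let $U_w$ be the group of principal units of $K_w$. For a sufficiently large finite set $S'\supseteq S$ disjoint from $T$, put
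$$V:=\prod_{v\in S'}\Ind_{G_w}^GV_w\times\prod_{v\in T}\Ind_{G_w}^GU_w\times\prod_{v\notin S'\cup T}\Ind_{G_w}^G\cO_w^\times,\qquad B:=\bigoplus_{v\in S'}\Z[G]b_v.$$
The maps $\mathcal W_v\to\mathcal W$ induce a surjection $V\to D$, with kernel $V^\theta$. A map $\beta:V\to B$ is induced by $V_w\to\Delta G_w\subseteq\Z[G_w]$ for $v\in S$, by an isomorphism $V_w/\cO_w^\times\cong\Z[G_w]$ for $v\in S'\setminus S$, and by zero on the other factors. It lifts $D\to\Delta G\subseteq\Z[G]$ along a map $B\to\Z[G]$ which sends $b_v$ to $1$ for $v\in S$, and whose kernel is denoted by $B^\theta$. By definition,
$$\nabla_S^T(K):=\coker(\beta:V^\theta\to B^\theta).$$
The kernel of $V^\theta\to B^\theta$ is the group $\cO_{K,S,T}^\times$ of $S$--units congruent to $1$ at the primes above $T$, and there is an exact sequence
\begin{equation}\label{RWseq}
0\longrightarrow Cl_S^T(K)\longrightarrow\nabla_S^T(K)\longrightarrow\Div_S^0(K)\longrightarrow0.
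\end{equation}
Here $Cl_S^T(K)$ is the ray class group modulo the primes above $T$, divided by the classes of the primes above $S$, and $\Div_S^0(K)$ is the group of divisors of degree zero supported above $S$. The first map lifts an id\`ele class from $D$ to $V$ and applies $\beta$. The second sends $b_v$ to $w$ for $v\in S$, and to $0$ for $v\notin S$.

The next lemma is standard (cf.\ \cite[Appendix A]{DK}).

\begin{lemma}\label{square}
The $\Z_p[G]$--module $\nabla_S^T(K)_p$ has a square presentation.
\end{lemma}

\begin{proof}
By Tate's theorem on fundamental classes, $D$ and the $V_w$ are cohomologically trivial. So is $\cO_w^\times$ for unramified $v$, while $U_w$ is uniquely $p$--divisible for $v\in T$. Hence $V^\theta_p$ is cohomologically trivial. It is $\Z_p$--free, since $T$ contains a prime not above $p$, and therefore it is projective. By the unit theorem, $\Q\otimes V^\theta\cong\Q\otimes B^\theta$. As $\Z_p[G]$ is a product of local rings and $B^\theta\cong B/\Z[G]b_{v_\infty}$ is free, $V_p^\theta$ is free of the same rank as $B_p^\theta$.
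\end{proof}

\subsection{Generators and relations}

\begin{definition}\label{defn}
Let $\cA$ be a pro--$p$ ring and $\rho:G_F\to\cA^\times$ a continuous character, unramified outside $S\cup T$. We let $\nabla_S^T(\rho)$ be the profinite $\cA$--module generated by symbols $b_v$, for $v\in S$, and $[g]$, depending continuously on $g\in G_F$, subject to the relations
\begin{gather*}
[gh]=[g]+\rho(g)[h],\qquad b_{v_\infty}=0,\\
[g]=0\quad(g\in I_v,\ v\notin S\cup T),\qquad [g]=(\rho(g)-1)b_v\quad(g\in G_{F_v},\ v\in S).
\end{gather*}
\end{definition}

In other words, a map from $\nabla_S^T(\rho)$ to a finite $\cA$--module $M$ is a continuous crossed homomorphism $G_F\to M$, together with elements $b_v\in M$, satisfying these relations. \emph{The construction visibly commutes with change of the ring $\cA$.} On $\ker\rho$, the map $g\mapsto[g]$ is a homomorphism, and $[hgh^{-1}]=\rho(h)[g]$ for $h\in G_F$.

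\begin{proposition}\label{identify}
Let $\rho_K:G_F\to(\Z_p[G]^-)^\times$ be the tautological character. Then $\nabla_S^T(K)_p^-\cong\nabla_S^T(\rho_K)$, and \eqref{RWseq} becomes
\begin{equation}\label{seq}
0\longrightarrow Cl_S^T(K)_p^-\longrightarrow\nabla_S^T(\rho_K)\longrightarrow\Div_S(K)_p^-\longrightarrow0.
\end{equation}
The first map sends the class with Artin symbol $g\in G_K$ to $[g]$, and the second sends $b_v$ to $w$.
\end{proposition}

\begin{proof}
Since $V/V^\theta=D$, the pushout of $B\leftarrow V\to D$ is $B/\beta(V^\theta)$. Its quotient by $b_{v_\infty}$ is $\nabla_S^T(K)$. So a map from $\nabla_S^T(K)$ to a finite $\Z_p[G]^-$--module $M$ consists of a crossed homomorphism $\xi:\mathcal W\to M$ and elements $b_v\in M$, for $v\in S'$, such that $b_{v_\infty}=0$ and the two induced maps on $V$ agree. Agreement means that
\begin{itemize}
\item for $v\in S$, we have $\xi(g)=(g-1)b_v$ on $\mathcal W_v$;
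\item $\xi$ kills the product of the groups $U_w$ above $T$ and $\cO_w^\times$ away from $S\cup T$;
\item for $v\in S'\setminus S$, the element $b_v$ has a value determined by $\xi$.
\end{itemize}
Such a $\xi$ factors through the Galois group over $F$ of the class field belonging to $Cl_S^T(K)$. So does a crossed homomorphism as in Definition \ref{defn}, because $T$ has no $p$--adic primes. On this Galois group the two sets of conditions coincide. The description of the maps follows from that in \eqref{RWseq}, since the infinite places and the degree contribute nothing to the minus part.
\end{proof}

\subsection{Passage to the cyclotomic tower}
In \cite{GP2}, the transition maps defining $\nabla_S^T(H_\infty)_p$ are induced by the natural projections between the free modules $B^\theta$, so they are surjective. Nothing else about them matters.

\begin{corollary}\label{tower}
Let $\rho:G_F\to(\Z_p[[\cG]]^-)^\times$ be the tautological character.
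\begin{enumerate}
\item For any system of surjective $\cG$--equivariant transition maps, $\varprojlim\nabla_S^T(H_n)_p^-\cong\nabla_S^T(\rho)$.
\item The module $\nabla_S^T(\rho)$ has a square presentation.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $\nabla_S^T(\rho)=\varprojlim\nabla_S^T(\rho_{H_n})$, and this module is finitely generated by Nakayama's lemma.

(1) The sets of surjections $\nabla_S^T(\rho)\to\nabla_S^T(H_n)_p^-$ form a projective system of nonempty compact sets. Choose a compatible family. Its members induce surjections $\nabla_S^T(\rho_{H_n})\to\nabla_S^T(H_n)_p^-$ between isomorphic Noetherian modules, which must be bijective. Now take the limit.

(2) It suffices to treat each local factor $R$ of $\Z_p[[\cG]]^-$, as square matrices can be enlarged by identity blocks. Let $R_n$ be its quotient at level $n$, and write $\nabla_S^T(\rho)\otimes R=R^k/Y$. Since $R_n$ is local, Lemma \ref{square} and Schanuel's lemma show that the image of $Y$ in $R_n^k$ has $k$ generators. The $k$--tuples in $Y$ which generate this image form a nonempty closed subset of $Y^k$, decreasing with $n$. A tuple in the intersection generates $Y$.
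\end{proof}

\section{The Equivariant Main Conjecture}

\subsection{The classical main conjecture}\label{classical}
By Corollary \ref{tower}, Theorem \ref{main} depends only on $H_\infty$. Adjoining $\mu_p$ preserves \eqref{hyp}, and makes the old ring $\Z_p[[\cG]]^-$ a direct factor of the new one. So we may assume that $\mu_p\subseteq H$. Write $\cG=G\times\Gamma$, with $G$ finite and $\Gamma\cong\Z_p$, and replace $H$ by the fixed field of $\Gamma$.

We call $\rho':G_F\to\cA^\times$ \emph{admissible} for $(S,T)$ if it comes from a continuous ring map $\Z_p[[G(K_\infty/F)]]^-\to\cA$, for some CM field $K$, finite and abelian over $F$, which satisfies \eqref{hyp}. The image $\Theta_S^T(\rho')$ of $\Theta_S^T(K_\infty/F)$ does not depend on $K$. For a prime $q\notin S\cup T$, with Frobenius $\sigma_q$, the definition gives
\begin{equation}\label{euler}
\begin{aligned}
\Theta_{S\cup\{q\}}^T(\rho')&=(1-\rho'(\sigma_q)^{-1})\,\Theta_S^T(\rho'),\\
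\Theta_S^{T\cup\{q\}}(\rho')&=(1-\rho'(\sigma_q)^{-1}\N q)\,\Theta_S^T(\rho').
\end{aligned}
\end{equation}

An odd character $\chi$ of $G$ maps $\Z_p[[\cG]]^-$ to $\Lambda_\chi:=\Z_p[\chi][[\Gamma]]$, and $\Z_p[[\cG]]^-[1/p]$ is a product of principal ideal domains $\Lambda_\chi[1/p]$. For a finitely generated $\Lambda$--torsion $\Z_p[[\cG]]$--module $M$, let $\ch_\chi(M)$ be the characteristic ideal of $M\otimes_{\Z_p[[\cG]]}\Lambda_\chi[1/p]$. Let $\mathcal L_\chi$ be the Deligne--Ribet function. It lies in the fraction field of $\Lambda_\chi$, and its value at each finite order character $\nu$ of $\Gamma$ is $L_{S_\infty\cup S_p}((\chi\nu)^{-1},0)$. Finally, let $X:=\varprojlim Cl(H_n)_p^-$, which is finitely generated and $\Lambda$--torsion by Iwasawa's theorem.

\begin{theorem}[Wiles, {\cite[Theorem 1.2]{Wiles}}]\label{wiles}
For every odd character $\chi$ of $G$, we have $\ch_\chi(X)=\mathcal L_\chi\cdot\ch_\chi(\Z_p(1))$.
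\end{theorem}

The characters $\chi$ are of type S in Wiles's terminology, and their order may be divisible by $p$. The last factor is nontrivial only for the Teichm\"uller character. We also use the classical equality
\begin{equation}\label{cnf}
\mu(X)=\sum_{\chi\text{ odd}}v_p(\mathcal L_\chi),
\end{equation}
where $v_p$ is the Gauss valuation with $v_p(p)=1$. It holds because, by Iwasawa's formula and the analytic class number formula, both sides equal $\lim p^{-n}\ord_p|Cl(H_n)_p^-|$.

\begin{proposition}\label{rational}
Let $f$ be the determinant of a square presentation of $\nabla_S^T(\rho)$, and let $\Theta:=\Theta_S^T(H_\infty/F)$.
\begin{enumerate}
\item The elements $f$ and $\Theta$ generate the same ideal of $\Z_p[[\cG]]^-[1/p]$, and $\mu(f)=\mu(\Theta)<\infty$.
\item If $\rho':G_F\to\cA^\times$ is admissible for $(S,T)$, then $\Fitt_\cA(\nabla_S^T(\rho'))$ is principal, and it generates the same ideal of $\cA[1/p]$ as $\Theta_S^T(\rho')$.
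\end{enumerate}
\end{proposition}

\begin{proof}
Put $E_n:=(\cO_{H_n,S,T}^\times)_p^-$ and $Y_n:=\Div_S(H_n)_p^-$, and let $\F_w$ be the residue field at $w$. By \eqref{seq} and the definition of ray class groups, we have exact sequences
\begin{gather*}
0\to\mu_{p^\infty}(H_n)\to\Bigl(\bigoplus_{w\mid T}\F_w^\times\Bigr)_p^-\to Cl^T(H_n)_p^-\to Cl(H_n)_p^-\to0,\\
0\to E_n\to Y_n\to Cl^T(H_n)_p^-\to\nabla_S^T(\rho_{H_n})\to Y_n\to0.
\end{gather*}
We take projective limits, using restriction of primes on the last $Y_n$ and norms on the units, ideals and class groups. For large $n$, the primes above $S_p$ are totally ramified in $H_{n+1}/H_n$ and the other finite primes above $S$ are inert. Then $G(H_{n+1}/H_n)$ acts trivially on $E_{n+1}\subseteq Y_{n+1}$, so $E_{n+1}=E_n$ and the norm is multiplication by $p$. Hence $\varprojlim E_n=0$. Only the $p$--adic primes survive in the limit of the first $Y_n$, while all primes survive in the last. Therefore $\nabla_S^T(\rho)$ is $\Lambda$--torsion, its $\mu$--invariant is $\mu(X)$, and
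$$\ch_\chi(\nabla_S^T(\rho))=\frac{\ch_\chi(X)}{\ch_\chi(\Z_p(1))}\prod_{v\in T}\ch_\chi\bigl(\Ind_{\cG_v}^{\cG}\Z_p(1)\bigr)\prod_{v\in S,\ v\nmid p\infty}\ch_\chi\bigl(\Ind_{\cG_v}^{\cG}\Z_p\bigr).$$
The factor at $v$ is trivial if $\chi$ is ramified at $v$. Otherwise, it is generated by $\chi(1-\sigma_v^{-1}\N v)$, respectively $\chi(1-\sigma_v^{-1})$. These are exactly the Euler factors by which $\chi(\Theta)$ differs from $\mathcal L_\chi$, and they have $v_p=0$ because $\sigma_v$ has infinite order. So (1) follows from Theorem \ref{wiles} and \eqref{cnf}. Part (2) follows by base change from (1), applied to the tower $K(\mu_{p^\infty})$.
\end{proof}

It remains to show that $f$ divides $\Theta$. Write $G=G'\times P$, where $P$ is the Sylow $p$--subgroup. \emph{Until the end of Proposition \ref{divides}, we work over one local factor}
$$R=\mathbf e\,\Z_p[[\cG]]=\cO[P][[\Gamma]]$$
of $\Z_p[[\cG]]^-$, where $\mathbf e\in\Z_p[G']$ is a primitive idempotent. We keep the names $\rho$, $f$ and $\Theta$ for the components over $R$, put $\nabla:=\nabla_S^T(\rho)$, and use the notation of \S\ref{polys}.

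Let $A\in M_k(R)$ present $\nabla$ on generators $e_1,\dots,e_k$, with $f=\det A$. Invertible matrices lift from the discrete valuation ring $\Omega$ to $R$. So, by the Smith normal form, we may assume that
\begin{equation}\label{smith}
A\equiv\begin{pmatrix}0_{d\times d}&0\\0&A_1\end{pmatrix}\pmod\fq,\qquad\det A_1\neq0\text{ in }\Omega.
\end{equation}
If $d=0$, then $\mu(f)=0$ and Lemma \ref{gauss}(1) gives $f\mid\Theta$. So we assume that $d\geq1$.

Choose $\varpi$ as in Lemma \ref{poly}, and $n_0$ such that $\Gamma^{p^{n_0}}$ fixes all finite primes of $H_\infty$ above $S$. With $\kappa$ the cyclotomic character, put
$$\eta:=\varpi\,(\gamma-\kappa(\gamma))\,\omega_{n_0}\notin\fq.$$
Let $\mathbf 1_{k\times d}$ consist of the first $d$ columns of the identity matrix. For $C\in M_{d\times k}(R)$ and $E\in M_d(R)$, define
$$\mathbf M(x):=\begin{pmatrix}A&\eta\,\mathbf 1_{k\times d}\\C&E+x\mathbf 1_{d\times d}\end{pmatrix},\qquad\Phi(x):=\det\mathbf M(x)=fx^d+\cdots.$$
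If $C_1$ consists of the first $d$ columns of $C$, then
\begin{equation}\label{ab}
\Phi\equiv f\det(E+x)\pmod\varpi,\qquad\Phi\equiv\pm\eta^d\det A_1\det C_1\pmod\fq.
\end{equation}
Thus $\Phi$ always satisfies condition (a) of Lemma \ref{poly}, and it satisfies (b) as soon as $\Phi(0)\notin\fq$.

\subsection{The auxiliary primes}
For $m\geq1$, let $F^{(m)}$ be the finite extension of $F$ generated by all $p^m$--th roots of all $y\in F^\times$ for which $(y)$ is the $p^m$--th power of an ideal.

\begin{lemma}\label{psi}
If $q\nmid p$ splits completely in $F^{(m)}$, then there is a character $\psi_q:G_F\to\Z/p^m$ which is unramified outside $q$ and surjective on $I_q$.
\end{lemma}

\begin{proof}
We have $\F_q^\times/p^m\cong\Z/p^m$. The kernel of $\F_q^\times/p^m\to Cl^{\{q\}}(F)/p^m$ is represented by elements $y$ as above, and these are $p^m$--th powers modulo $q$. So the map is injective. It splits, since $\Z/p^m$ is self--injective.
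\end{proof}

Let $L_n$ be the fixed field of $P\times\Gamma^{p^n}$. It contains $\mu_p$, and
$$\Omega_n:=\Omega/t^{p^n}=\mathbf e\,\F_p[G(L_n/F)].$$
Identify $\mu_p$ with $\F_p$, let $\langle\ ,\ \rangle:G_{L_n}\times L_n^\times/p\to\F_p$ be the Kummer pairing, and put
$$\{g,y\}:=\sum_{\sigma\in G(L_n/F)}\langle g,\sigma^{-1}y\rangle\,\sigma.$$
This is $\F_p[G(L_n/F)]$--linear in $y$.

\begin{lemma}\label{kummer}
There is an integer $c$ such that, for every $n$, one can find $y_1,\dots,y_d\in L_n^\times$ and $h_1,\dots,h_d\in G_{H_\infty}$ with the following properties.
\begin{enumerate}
\item Each $y_j$ is congruent to $1$ at the primes above $T$, has valuation divisible by $p$ outside $S$, and has its class in $\mathbf e(L_n^\times/p)$.
\item In $\Omega_n$, we have $\{h_i,y_i\}=t^c$, and $\{h_i,y_j\}=0$ for $i\neq j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here ``bounded'' means bounded independently of $n$. The number of finite primes of $L_n$ above $S\cup T$ is bounded.

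View $A$ over $\cO[\Gamma/\Gamma^{p^n}]$, where it presents $\mathbf e\nabla_S^T(L_n)_p$. By \eqref{smith}, its first $d$ columns have the form $pa_1,\dots,pa_d$. The class $\mathfrak c_j$ of $a_j$ in $\coker A$ is killed by $p$, so it lies in $\mathbf e\,Cl_S^T(L_n)_p$ by \eqref{seq}. Represent it by an ideal $\mathfrak a_j$ of $\cO_{L_n,S}$, and write $\mathfrak a_j^p=(y_j)$ with $y_j\equiv1$ above $T$. After applying an element of $\Z[G']$ congruent to $\mathbf e$ modulo $p$ to $\mathfrak a_j$ and $y_j$, we have (1).

The map $\Omega_n^d\to H_\infty^\times/p$, $\alpha\mapsto\prod y_j^{\alpha_j}$, has kernel of bounded order. This follows from three observations.
\begin{itemize}
\item The kernel of $L_n^\times/p\to H_\infty^\times/p$ is $\mathrm{Hom}(P\times\Gamma^{p^n},\mu_p)$, which has bounded order.
\item If $\prod y_j^{\alpha_j}$ is a $p$--th power in $L_n$, then $\sum\alpha_j\mathfrak c_j$ is a $p$--torsion element of the kernel of $Cl_S^T(L_n)\to Cl_S(L_n)$. This kernel has a bounded number of generators.
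\item If $\sum\alpha_j\mathfrak c_j=0$, lift $\alpha$ and write $\sum\alpha_ja_j=Az$. Then $(\alpha,0)-pz\in\ker A$. The $\Z_p$--rank of $\ker A$ is that of $\coker A$, which is bounded by \eqref{seq}.
\end{itemize}
Let $p^c$ be a bound, and let $Y$ be the image of the map. By Kummer theory, every linear form $Y\to\F_p$ is $\langle h,\cdot\rangle$ for some $h\in G_{H_\infty}$. Equivalently, every $\Omega_n$--linear map $Y\to\Omega_n$ is $\{h,\cdot\}$. Hence the vectors $(\{h,y_j\})_j$ form a submodule of $\Omega_n^d$ of order $|Y|$. Its index is at most $p^c$, so it contains $t^c\Omega_n^d$.
\end{proof}

Put $\lambda:=dc+\ord_t(\eta^d\det A_1)$, the order being computed in $\Omega$. Fix $m\geq1$ and a prime $q_0\notin S\cup T$ which splits completely in $F^{(m)}$, and put $\psi_0:=\psi_{q_0}$. Then fix $n$ with $p^n>\lambda$, and elements $y_j$, $h_i$ as in Lemma \ref{kummer}.

\begin{lemma}\label{cheb}
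There are distinct primes $q_1,\dots,q_d\notin S\cup T\cup\{q_0\}$, above which all $y_j$ are units, and decomposition groups $G_{F_{q_i}}$, such that every Frobenius element $\phi_i\in G_{F_{q_i}}$ has the following properties.
\begin{enumerate}
\item $\phi_i$ fixes $H_nF^{(m)}$.
\item $[\phi_i]=\eta e_i$ in $\nabla/(p^m,\omega_n)$.
\item $\{\phi_i,y_j\}=\{h_i,y_j\}$, for all $j$.
\item $\psi_0(\phi_i)=-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
These conditions depend only on the image of $\phi_i$ in a finite quotient of $G_F$. By Chebotarev's theorem, it suffices to find, for each $i$, one element of $G_F$ which satisfies them.

Let $\fX=\fX^+\oplus\fX^-$ be the maximal abelian pro--$p$ quotient of $G_{H_\infty}$. The map $[\,\cdot\,]:\fX\to\nabla$ is $\Z_p[[\cG]]$--linear, so it kills $\fX^+$. By the limit of the sequences \eqref{seq}, its image contains $\omega_{n_0}\nabla$. Choose $h_i'\in\fX^-$ with $[h_i']=\omega_{n_0}e_i$. Let $h_i^+$ be the component of $h_i$ in $\fX^+$, and let $g_i\in G_{H_\infty}$ be a lift of
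$$h_i^++\varpi(\gamma-\kappa(\gamma))h_i'.$$
Then $g_i$ satisfies (2). It satisfies (3), because the Kummer pairing between $\fX^-$ and $(L_n^\times/p)^-$ is trivial. For $y\in F^\times$, the Kummer character $\fX\to\mu_{p^m}$ of $y$ is $\cG$--equivariant, so it kills $\fX^+$ and $(\gamma-\kappa(\gamma))\fX$. This gives (1).

Conditions (1)--(3) involve only extensions unramified at $q_0$. So we can multiply $g_i$ by an element of $I_{q_0}$ to obtain (4) as well.
\end{proof}

Put $Q:=\{q_1,\dots,q_d\}$ and $\psi_i:=\psi_{q_i}$. Choose $\tau_i\in I_{q_i}$ with $\psi_i(\tau_i)=1$; it generates the maximal pro--$p$ quotient of $I_{q_i}$. Multiplying $\phi_i$ by a power of $\tau_i$, we arrange that $(\psi_1+\dots+\psi_d)(\phi_i)=0$. Put
$$\overline R:=R/(p^m,\omega_n),\qquad\cM:=\nabla_S^{T\cup Q}(\rho)\otimes_R\overline R.$$
For $a\in\Z$, let $\cM_a$ be the quotient of $\cM$ by the $d$ elements $[\phi_i\tau_i^a]=[\phi_i]+a[\tau_i]$.

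\begin{proposition}\label{matrix}
There are matrices $C$ and $E$ such that $\mathbf M(a)$ presents the $\overline R$--module $\cM_a$ for every $a\in\Z$, and $\Phi(0)\notin(\fq,t^{\lambda+1})$.
\end{proposition}

\begin{proof}
By Definition \ref{defn}, the kernel of $\nabla_S^{T\cup Q}(\rho)\to\nabla$ is generated by the $[\tau_i]$. Frobenius acts on tame inertia at $q_i$ by $\N q_i$, so we have an exact sequence
$$\bigoplus_{i=1}^dR/(\rho(\phi_i)-\N q_i)\longrightarrow\nabla_S^{T\cup Q}(\rho)\longrightarrow\nabla\longrightarrow0.$$
After inverting $p$, the $\Q_p$--dimension of the middle term is the sum of the other two dimensions, by Proposition \ref{rational} and \eqref{euler}. The first term has no $p$--torsion, since $\rho(\phi_i)-\N q_i\notin\fq$. Hence the first map is injective.

Lift the $e_j$. Then $\nabla_S^{T\cup Q}(\rho)$ is generated by $e_1,\dots,e_k,[\tau_1],\dots,[\tau_d]$, and its relations are the columns of a matrix $\binom AC$ together with $(\rho(\phi_i)-\N q_i)[\tau_i]=0$. The latter are trivial over $\overline R$, by Lemma \ref{cheb}(1). By Lemma \ref{cheb}(2), we have $[\phi_i]=\eta e_i+\sum_jE_{ji}[\tau_j]$ in $\cM$, for some matrix $E$. This proves the first assertion.

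For the second, compose the equivariant homomorphism $[\,\cdot\,]:G_{L_n}\to\cM/\fq$ with the Artin map, and evaluate at the principal id\`ele $y_j$. The sum of the local terms is zero. The terms above $S$ vanish by Definition \ref{defn}. The other terms away from $Q$ vanish by Lemma \ref{kummer}(1), since $p$ kills $\cM/\fq$ and the homomorphism is tame at $T$ and unramified outside $T\cup Q$. At the chosen prime above $q_i$, a unit $y$ contributes $u_i\langle\phi_i,y\rangle[\tau_i]$ for a fixed $u_i\in\F_p^\times$, because $\langle\phi_i,\cdot\rangle$ identifies $\F_{q_i}^\times/p$ with $\F_p$. Summing over the conjugates of these primes gives
$$0=\sum_iu_i\{\phi_i,y_j\}[\tau_i]=u_jt^c[\tau_j]\qquad\text{in }\cM/\fq.$$
So the $[\tau_j]$ span an $\Omega$--module of length at most $dc$. By \eqref{smith}, the quotient of $\cM_0/\fq$ by the $[\tau_j]$ is a quotient of $(\Omega/\eta)^d\oplus\coker A_1$. Hence $\cM_0/\fq$ has length at most $\lambda$. This module is the reduction modulo $t^{p^n}$ of the cokernel of $\mathbf M(0)$ over $\Omega$. Since $p^n>\lambda$, that cokernel itself has length at most $\lambda$. In other words, $\ord_t\Phi(0)\leq\lambda$.
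\end{proof}

\subsection{The leading terms}
We keep the choices made above, and put
$$R':=R[\delta]/(1+\delta+\dots+\delta^{p^m-1}),\qquad s:=1-\delta,\qquad\epsilon:=1-\rho(\sigma_{q_0})^{-1}\notin\fq.$$
The ring $R'$ is local and free over $R$, and $R'/s=R/p^m$. In particular $s$ divides $p^m$, so $\mu(s)<\infty$ and $s$ is a non zero--divisor on $R'/\omega_n$. Since $s$ is nilpotent modulo $p$, the elements of $R'$ outside $(\fq,s)$ have $\mu=0$.

For $a\in\Z$, consider the character
$$\rho_a:=\rho\cdot\delta^{\,a\psi_0+\psi_1+\dots+\psi_d}:G_F\longrightarrow R'^\times.$$
The $\psi_i$ cut out totally real fields unramified at $T$, so $\rho_a$ is admissible for $(S^*,T)$, where $S^*:=S\cup\{q_0\}\cup Q$. We have $\rho_a\equiv\rho$ modulo $s$. Modulo $\omega_n$, we have $\rho_a(\tau_i)=\delta$ and $\rho_a(\phi_i\tau_i^a)=1$.

\begin{proposition}\label{alg}
The ideal $\Fitt_{R'}(\nabla_{S^*}^T(\rho_a))$ has a generator $f_a$ with
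$$f_a\equiv s^d\epsilon\,\Phi(a)\pmod{(s^{d+1},\omega_n)}.$$
\end{proposition}

\begin{proof}
Let $f_a$ be any generator, and work over $R'/\omega_n$. There $\rho_a(G_{F_{q_i}})$ is a $p$--group for $i\geq1$. So a crossed homomorphism on $G_{F_{q_i}}$ factors through the maximal pro--$p$ quotient, which is generated by $\tau_i$ and $\phi_i\tau_i^a$. The relations of Definition \ref{defn} at $q_i$ therefore reduce to
$$[\phi_i\tau_i^a]=0,\qquad sb_{q_i}=-[\tau_i].$$
Let $\cM'$ be the quotient of $\nabla_{S\cup\{q_0\}}^{T\cup Q}(\rho_a)/\omega_n$ by the elements $[\phi_i\tau_i^a]$. By \eqref{adjoin}, $(f_a)=s^d\Fitt(\cM')$. Hence $f_a=s^dg$ in $R'/\omega_n$, where $g$ generates $\Fitt(\cM')$.

Modulo $s$ the character is unramified at $q_0$. So $\cM'/s$ is obtained from $\cM_a$ by adjoining a generator $b_{q_0}$ and the relation $(\rho(\sigma_{q_0})-1)b_{q_0}=[\sigma_{q_0}]$. By \eqref{adjoin} and Proposition \ref{matrix}, the elements $g$ and $\epsilon\Phi(a)$ generate the same ideal of the local ring $\overline R$. They thus differ by a unit, which we lift to $R'$ and absorb in $f_a$.
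\end{proof}

\begin{proposition}\label{an}
There is a polynomial $Z=\Theta x^d+\cdots$ in $R[x]$, of degree $d$, such that for all $a\in\Z$
$$\theta_a:=\Theta_{S^*}^T(\rho_a)\equiv s^d\epsilon\,Z(a)\pmod{(s^{d+1},\omega_n)}.$$
\end{proposition}

\begin{proof}
We work in the group ring over $R/\omega_n$ of $(\Z/p^m)^{d+1}=\langle\delta_0,\dots,\delta_d\rangle$. Put $s_i:=1-\delta_i$ and $\cI:=(s_0,\dots,s_d)$. Let $\pi_i$ be the endomorphism which sends $\delta_i$ to $1$ and fixes the other $\delta_j$. For $J\subseteq\{0,\dots,d\}$, put
$$\Theta_J:=\Theta^T_{S\cup\{q_i\,:\,i\in J\}}\Bigl(\rho\prod_{i\in J}\delta_i^{\psi_i}\Bigr).$$
Let $\cI_0:=(\epsilon)+\cI$, and $\cI_i:=\cI$ for $i\geq1$. We claim that $\Theta_J\in\prod_{i\in J}\cI_i$. Indeed, $\bigl(\prod_{i\in J}(1-\pi_i)\bigr)\Theta_J$ is divisible by $\prod_{i\in J}s_i$, as one checks on group elements. Expand this product of operators. By \eqref{euler} and Lemma \ref{cheb}(1), each term other than $\Theta_J$ is $\pm\Theta_{J'}$, for some $J'\subsetneq J$, times one Euler factor in $\cI_i$ for each $i\in J\setminus J'$. The claim follows by induction on $|J|$.

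Consequently, there is a form $\mathcal Z$ of degree $d$ over $R$ with
$$\Theta_{\{0,\dots,d\}}\equiv\epsilon\,\mathcal Z(s_0,\dots,s_d)\pmod{\cI^{d+1}}.$$
Apply $\pi_1\cdots\pi_d$. By \eqref{euler} and Lemma \ref{cheb}(4),
$$\epsilon\,\mathcal Z(s_0,0,\dots,0)\equiv s_0^d\,\Theta_{\{0\}}\equiv\epsilon\,\Theta s_0^d\pmod{\cI^{d+1}}.$$
So we may take the coefficient of $s_0^d$ in $\mathcal Z$ to be $\Theta$. Now map to $R'/\omega_n$ by $\delta_0\mapsto\delta^a$ and $\delta_i\mapsto\delta$ for $i\geq1$. Since $1-\delta^a\equiv as$ modulo $s^2$, the polynomial $Z(x):=\mathcal Z(x,1,\dots,1)$ has the required property.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proposition}\label{divides}
We have $\Theta\in fR$.
\end{proposition}

\begin{proof}
Consider the compact space of all triples $(C,E,Z)$, where $C\in M_{d\times k}(R)$, $E\in M_d(R)$ and $Z=\Theta x^d+\cdots\in R[x]$ has degree $d$. Let $\mathcal K_m$ be the closed subset on which
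$$\Phi(0)\notin(\fq,t^{\lambda+1})\qquad\text{and}\qquad Z(a)\in(\Phi(a),p^m)\ \text{ for all }a\in\Z.$$
We show that $\mathcal K_m$ is nonempty. Keep $m$ and $q_0$ fixed, so that $R'$ and $\epsilon$ are fixed, and let $n\to\infty$. For each large $n$, Propositions \ref{matrix}, \ref{alg} and \ref{an} provide a triple $(C,E,Z)$ and elements $f_a,\theta_a\in R'$, for $0\leq a<p^m$. We have $\theta_a\in f_aR'[1/p]$, by Proposition \ref{rational}(2). Pass to a subsequence along which all these data converge, and let $(C,E,Z)$ now denote the limit.

The ideal $(\fq,t^{\lambda+1})$ is open, so $\Phi(0)$ is still outside it. By \eqref{ab}, $\Phi(a)\notin\fq$ for all $a$. Since $\omega_n\to0$, the limits of $f_a$ and $\theta_a$ have the form $s^dg$ and $s^dz$, with
$$g\equiv\epsilon\,\Phi(a),\qquad z\equiv\epsilon\,Z(a)\pmod s.$$
In particular, $\mu(g)=0$. Lemma \ref{gauss}(2) gives $z\in gR'$. Reduce modulo $s$ and cancel $\epsilon$, which is a non zero--divisor on $R/p^m$. We obtain $Z(a)\in(\Phi(a),p^m)$ for $0\leq a<p^m$, and hence for all $a\in\Z$. So $\mathcal K_m\neq\emptyset$.

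Since $\lambda$ does not depend on $m$, the sets $\mathcal K_m$ decrease, and they have a common point. At such a point $Z(a)\in\Phi(a)R$ for all $a$, because the ideals of $R$ are closed. Together with \eqref{ab}, this verifies all the hypotheses of Lemma \ref{poly}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We return to the full ring $\Z_p[[\cG]]^-$. By Corollary \ref{tower}, the module $\nabla_S^T(H_\infty)_p^-$ is the cokernel of a square matrix. Its determinant $f$ is a non zero--divisor, by Proposition \ref{rational}(1). So the matrix is injective, which gives the exact sequence.

By Proposition \ref{divides}, applied to each local factor, $\Theta=uf$ for some $u\in\Z_p[[\cG]]^-$. By Proposition \ref{rational}(1), the element $u$ becomes a unit after inverting $p$, and $\mu(u)=0$. Lemma \ref{gauss}(1), with $\theta=1$, shows that $u$ is a unit. Hence the Fitting ideal $(f)$ equals $(\Theta)$.
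\end{proof}

\begin{remark}
By Proposition \ref{identify} and base change, Theorem \ref{main} gives
$$\Fitt_{\Z_p[G(H_n/F)]^-}\bigl(\nabla_S^T(H_n)_p^-\bigr)=\bigl(\Theta_S^T(H_n/F)\bigr),\qquad\text{for all }n\geq0.$$
This is the finite level equality which \cite{GP2} obtains from \cite{DK} and \cite{GP1}.
\end{remark}

\end{document}
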